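\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}[section]
\newtheorem{Thm}{Theorem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}
\def\obs{\medskip\noindent{\bf Remark: }}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}

\begin{document}

\title{Elliptic Central Characters and Colorings\\ of the Triangular Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper computes the entropy of proper $Q$-colorings of the triangular lattice for every $Q\ge4$, proving formulas predicted by Baxter in 1970 and 1986. It also shows that for every $Q\ge 5$ there is a unique measure of maximal entropy, and that its correlations decay exponentially. The main tool is a family of elliptic functions which label eigenvectors of a transfer matrix. We call them elliptic central characters, after the analogous objects which Etingof and Moura \cite{EM} introduced to label blocks of representations of quantum affine algebras.

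The triangular lattice is $\Z^2$ with edges in the directions $(1,0)$, $(0,1)$, $(1,-1)$. Let $P_{m,n}(Q)$ be the number of proper $Q$-colorings of $\{0,\dots,m\}\times\{0,\dots,n\}$. For $Q>4$ write
$$Q=2-x-x^{-1},\qquad -1<x<0,$$
and set
$$W(Q)=-\frac1x\prod_{j\ge1}\frac{(1-x^{6j-3})(1-x^{6j-2})^2(1-x^{6j-1})}{(1-x^{6j-5})(1-x^{6j-4})(1-x^{6j})(1-x^{6j+1})},\qquad W(4)=\frac{\Gamma(1/3)}{\Gamma(2/3)^2}.$$
Thus $W(4)\approx1.461$ and $W(5)\approx2.264$. The sections are arranged as follows.

Section 1 recalls how to sum over colorings when $Q$ is not an integer.

Section 2 includes the transfer matrix of the coloring problem in a commuting family $T(z)$, built from an R-matrix.

Section 3 shows that, as the width of the lattice grows, every nonzero limit of eigenvalues of $T(z)$ is an elliptic central character. We classify these characters by their zeros and poles. They are products of shifts of the function
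$$\tau(z)=-z\,\frac{\Theta(x/z)\,\Theta(x^2/z)}{\Theta(xz)\,\Theta(x^2z)},\qquad \Theta(z)=\prod_{j\ge0}(1-x^{6j}z)(1-x^{6j+6}/z).$$
The number $\theta=\max_{|z|=|x|}|\tau(z)|$ is less than $1$. For $Q=5$ it is about $0.58$.

Section 4 proves that the block of the trivial character is one dimensional.

Sections 5 and 6 deduce the two main results.

\begin{Thm}\label{t1}
For all integers $Q\ge4$ and $m,n\ge1$,
$$W(Q)^{mn}\le P_{m,n}(Q)\le Q^{2(m+n)}\,W(Q)^{mn}.$$
In particular, the entropy per vertex is $\log W(Q)$.
\end{Thm}

\begin{Thm}\label{t2}
Let $Q\ge5$ be an integer.
\begin{enumerate}
\item Among the translation invariant probability measures on proper $Q$-colorings of the triangular lattice, exactly one has maximal entropy. Call it $\mu$.
\item Let $f,g\in L^2(\mu)$ depend on the colors in two opposite half planes, bounded by parallel lattice lines $n$ rows apart. Then
$$|{\rm Cov}_\mu(f,g)|\le\theta^n\,\|f\|_2\,\|g\|_2 .$$
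\item For any $\theta'>\theta$, the torus $(\Z/N)^2$ has $W(Q)^{N^2}(1+O(\theta'^N))$ proper $Q$-colorings. The uniform measure on them converges locally to $\mu$.
\end{enumerate}
\end{Thm}

The appendix checks two identities for the R-matrix. No computer calculation is used.

Baxter obtained $W(4)$ in \cite{B70} and $W(Q)$ in \cite{B86,B87}, the latter using a mapping due to Nienhuis \cite{Ni}. His derivations rest on assumptions about the solutions of the Bethe equations; see \cite{JSS} for a discussion. To our knowledge, only upper and lower bounds for the entropy had been proved \cite{ST}. The model is expected to be critical at $Q=4$ and disordered for $Q\ge5$. Uniqueness and exponential decay were proved for $Q\ge11$ by Salas and Sokal \cite{SS}, for $Q=10$ by Goldberg, Martin and Paterson \cite{GMP}, and for $Q=9$ by Jalsenius \cite{Ja}. We know of no such result for $5\le Q\le 8$. Those three papers treat all Gibbs measures, whereas Theorem \ref{t2} concerns measures of maximal entropy. We do not prove strong spatial mixing, nor that the rate $\theta$ is optimal.

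Several ingredients are classical. The R-matrix is that of Izergin and Korepin \cite{IK}, written in the chromatic algebra (see \cite{FK,VJS}). Its normalization comes from the inversion relation method \cite{St,B82}, and the functional relation for $T(z)$ comes from fusion \cite{KRS}. Baxter and Pearce \cite{BP} found the excitations of the hard hexagon model by dropping a small term from such a relation. Following an eigenvalue from an easy value of the parameter is a device of Yang and Yang \cite{YY}, used for the six-vertex model in \cite{DG}. What we add are norm estimates which justify dropping the small term, the deformation of a whole block in $Q$, and the uniqueness argument of Section 6.

\section{Colorings with a Real Number of Colors}

Let $Q\ge4$ be real. Everything in this section before Lemma \ref{l:coef} is standard \cite{Jo,HR,GHJ}.

For a partition $p$ of a finite set $V$, let $\delta_p$ stand for the condition that colors be constant on each block of $p$. A {\it kernel} on $V$ is a formal linear combination of the $\delta_p$. Kernels are multiplied by joining partitions. {\it Summation over the color of $v\in V$} deletes $v$ from its block, and multiplies by $Q$ if that block was $\{v\}$. The usual rules for finite sums hold, since they are polynomial in $Q$ and true for large integers $Q$. We write $[a\ne b]=1-\delta_{ab}$. An identity holds ``for $a\neq b$'' if it holds after multiplication by $[a\ne b]$.

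Kernels $X(\sigma,\sigma')$ on two rows of $N$ vertices form the {\it partition algebra} $\mathcal P_N$ under matrix multiplication. Its underlying space does not depend on $Q$, and its product is polynomial in $Q$. It has a transposition $X\mapsto X^\top$ and a trace $\tr X=\sum_\sigma X(\sigma,\sigma)$. For integer $Q$ it acts on $\mathcal H_N=(\C^Q)^{\otimes N}$, and $\tr$ is the trace of this action. The action is faithful if $Q\ge2N$.

Next consider operators on colorings $(v_0,\dots,v_n)$ of a path. Let $\mathcal T_n$ be the algebra generated by the multiplications $\delta_i=\delta_{v_{i-1}v_i}$, $1\le i\le n$, and the all-ones matrices $J_i$ acting on $v_i$, $0<i<n$. Its elements are kernels on the $2n$ vertices of a polygon, formed by two paths with common ends. We use the following facts.

\begin{enumerate}
\item[(T1)] The elements $Q^{1/2}\delta_i$, $Q^{-1/2}J_i$ identify $\mathcal T_n$ with the Temperley--Lieb algebra on $2n$ strands with loop value $Q^{1/2}$. Its basis diagrams are kernels $Q^{j/2}\delta_p$, with distinct $p$ and $|j|\le n$.
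\item[(T2)] Let $q+q^{-1}=Q^{1/2}$, $0<q\le1$. Sending a cup to $q^{-1/2}(\uparrow\downarrow+\,q\downarrow\uparrow)$, and a cap to its adjoint, gives a faithful $*$-representation of $\mathcal T_n$ on $(\C^2)^{\otimes 2n}$. The resulting norm is continuous in $Q\geq 4$, and does not change when the path is extended.
\item[(T3)] The trace on $\mathcal T_n$ is positive and faithful, and $\tr 1=Q^{n+1}$. So for integer $Q\ge4$ the action on colorings is faithful, and the norm of (T2) is its operator norm.
\end{enumerate}

Fix $Q_0>4$. The letter $K$ denotes constants which depend only on $Q_0$.

\begin{lem}\label{l:coef}
If $Q\ge Q_0$ and $X=\sum c_p\delta_p\in\mathcal T_n$, then $\sum|c_p|\le Q^{Kn}\|X\|$.
\end{lem}

\begin{proof}
Put $c=\;\uparrow\downarrow+\,q\downarrow\uparrow$. In $(\C^2)^{\otimes l}$ consider the vectors consisting of noncrossing copies of $c$ and of uncovered arrows which read $\downarrow^a\uparrow^b$. By bracket matching there are $2^l$ of them. Appending $\uparrow$ to such a vector gives another one. To append $\downarrow$, apply to the uncovered arrows the identity
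$$\uparrow^b\downarrow\;=\sum_{j=0}^{b-1}(-q)^j\uparrow^{b-1-j}c\uparrow^j+\,(-q)^b\downarrow\uparrow^b .$$
By induction these vectors form a basis, and the coordinates of any word in $\uparrow,\downarrow$ have $\ell^1$ norm at most $(1-q)^{-l}$.

Now apply $X\otimes1$ to $2n$ nested copies of $c$. The result is a combination of at most $2^{4n}$ words, with coefficients bounded by $\|X\|$. The same operation sends the diagrams of (T1) to distinct vectors of our basis. Hence $\sum|c_p|\le Q^{n/2}(2/(1-q))^{4n}\|X\|$, and $q$ is bounded away from $1$.
\end{proof}

\section{The R-Matrix and the Transfer Matrices}

Let $Q>4$, and write $W=W(Q)$. Put
$$\alpha(z)=-x(1-z)(1-x^3/z),\qquad \gamma(z)=(z-x^2)(1-x^3/z),\qquad \beta(z)=\gamma(x^3/z).$$
Label the corners of a unit square $a,b,c,d$, counterclockwise from the lower left, and define
$$R_z(a,b,c,d)=[a\ne b][b\ne c][c\ne d][d\ne a]\,\big(\alpha(z)+\beta(z)\delta_{ac}+\gamma(z)\delta_{bd}\big).$$
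We normalize it by $S_z=R_z/\kappa(z)$, where
$$\kappa(z)=g(z)g(x^3/z),\qquad g(z)=\prod_{j\ge0}\frac{(1-x^{6j+2}z)(1-x^{6j+3}z)}{(1-x^{6j+5}z)(1-x^{6j+6}z)}.$$
The function $\kappa$ has no zeros or poles for $|x|^5<|z|<|x|^{-2}$, and
\begin{equation}\label{e:g}
g(z)g(x^3z)=(1-x^2z)(1-x^3z),\qquad g(z)g(x^2z)=(1-x^2z)\,g(xz).
\end{equation}
Reflection of the square in a diagonal preserves $S_z$. Reflection in a horizontal or vertical line turns $S_z$ into $S_{x^3/z}$; this is {\it crossing symmetry}. Since $W=\kappa(x)/\alpha(x)$, on properly colored squares we have
\begin{equation}\label{e:special}
S_1=\delta_{bd},\qquad S_x=W^{-1}[b\ne d],\qquad S_{x^2}=W^{-1}[a\ne c],\qquad S_{x^3}=\delta_{ac}.
\end{equation}
So at $z=x$ these weights count colorings of the triangular lattice.

Let $R_i(z)$ be the operator which changes $v_i$ to $v_i'$ with weight $R_z(v_{i-1},v_i,v_{i+1},v_i')$, and let $S_i(z)=R_i(z)/\kappa(z)$. Set $\pi_i=(1-\delta_i)(1-\delta_{i+1})$ and
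$$P_i=\frac{[v_{i-1}\ne v_{i+1}]\,\pi_iJ_i\pi_i}{Q-2},\qquad P'_i=\frac{\delta_{v_{i-1}v_{i+1}}\,\pi_iJ_i\pi_i}{Q-1},\qquad P_i''=\pi_i-P_i-P_i'.$$
These are mutually orthogonal projections. They lie in $\mathcal T_n$, because $\delta_{v_{i-1}v_{i+1}}J_i=J_i\delta_i\delta_{i+1}J_i$. On their images $R_i(z)$ acts by $\gamma+(Q-2)\alpha$, $\gamma+(Q-1)(\alpha+\beta)$ and $\gamma$. That is,
\begin{equation}\label{e:spec}
R_i(z)=(1-x^2z)(1-x^3/z)P_i+(1-x^2/z)(1-x^3z)P_i'+(z-x^2)(1-x^3/z)P_i''.
\end{equation}

\begin{prop}\label{p:R}\hfill
\begin{enumerate}
\item $S_i(z)S_i(z^{-1})=\pi_i$ and $S_i(z)^*=S_i(\bar z)$. In particular $\|S_i(z)\|\le1$ for $|z|=1$.
\item For $a\ne a'$ and $p\ne b,b'$,
$$\sum_o S_{z/x}(a,b,p,o)\,S_{xz}(o,p,b',a')=S_z(a,b,b',a').$$
\item $R_1(z)R_2(zw)R_1(w)=R_2(w)R_1(zw)R_2(z)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from \eqref{e:spec} and \eqref{e:g}. Parts (b) and (c) are proved in the appendix.
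\end{proof}

For $\zeta=(\zeta_1,\dots,\zeta_N)$ define $T(z;\zeta)\in\mathcal P_N$ by
$$T(z;\zeta)(\sigma,\sigma')=\prod_{j\in\Z/N}S_{\zeta_jz}(\sigma_j,\sigma_{j+1},\sigma'_{j+1},\sigma'_j),$$
and put
\begin{equation}\label{e:E}
E(z;\zeta)=T(z/x;\zeta)\,T(xz;\zeta)-T(z;\zeta).
\end{equation}
We omit $\zeta$ when all $\zeta_j=1$. For fixed $\zeta$ the $T(z;\zeta)$ commute: insert $S(w)S(w^{-1})$ between two rows, where $w$ is the ratio of their parameters, and carry one factor around the cylinder by (c). Crossing symmetry gives
\begin{equation}\label{e:transp}
T(z;\zeta)^\top=T(x^3/z;\zeta^{-1}),\qquad E(z;\zeta)^\top=E(x^3/z;\zeta^{-1}).
\end{equation}
In particular $T(z)^*=T(x^3/\bar z)$. So for integer $Q$ the $T(z)$ have a common orthonormal eigenbasis in $\mathcal H_N$.

The difference $E$ is itself a transfer matrix. Let $L(z)=S_2(xz)S_1(z/x)\in\mathcal T_3$. Its entry from the path $(a,b,p,b')$ to the path $(a,o,a',b')$ is the summand in Proposition \ref{p:R}(b). When the corners $a,b,b',a'$ are fixed, we view it as a matrix with indices $o,p$. Let $G_i=R_i(x^{-2})$. By \eqref{e:spec}, $G_i$ is a nonnegative operator with support $\bar P_i=\pi_i-P_i$. Taking the inverse on the support, define
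$$U(z)=G_1^{-1/2}L(z)\,G_2^{1/2}.$$

\begin{prop}\label{p:fusion}\hfill
\begin{enumerate}
\item $E(z;\zeta)(\sigma,\sigma')$ is the trace of the product of the matrices $U(\zeta_jz)$, $j=1,\dots,N$, taken with corners $\sigma_j,\sigma_{j+1},\sigma'_{j+1},\sigma'_j$.
\item $U(x)=U(x^2)=0$.
\item $\|U(z)\|\le1$ for $|z|=1$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The entry of $T(z/x;\zeta)T(xz;\zeta)$ is the trace of the product of the $L(\zeta_jz)$. By Proposition \ref{p:R}(b), the entries of $P_1L(z)$ with $o\ne a,a'$ and $p\ne b,b'$ all equal $S_z(a,b,b',a')/(Q-2)$. Hence $P_1L\bar P_2=0$. Insert $P+\bar P$ between consecutive factors of the trace. Only two terms survive. The term with $P$ everywhere is $T(z;\zeta)$. The term with $\bar P=G^{1/2}G^{-1/2}$ everywhere is the stated trace.

(b) By \eqref{e:special}, for $z=x$ and $z=x^2$ the entries of $L(z)$ do not depend on $p\neq b,b'$, and they vanish if $b=b'$. So $L\bar P_2=0$.

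(c) Let $L'=S_2(z/x)S_1(xz)$. Proposition \ref{p:R}(c) gives $LG_2=G_1L'$. For $|z|=1$, Proposition \ref{p:R}(a) gives $L'L^*=\pi_1\pi_2$. Therefore $UU^*=\bar P_1\pi_2$, which is a projection.
\end{proof}

Let $Z_{m,n}(z)\in\mathcal T_{m+n}$ be the product of the weights $S_z$ over a rectangle of $m\times n$ squares, summed over the interior colors. As an operator from the bottom and right sides to the left and top sides, it is a product of $mn$ operators $S_i(z)$. We write $\spr$ for the spectral radius.

\begin{lem}\label{l:close}
Let $Q\ge Q_0$. In the algebra $\mathcal P_N$,
$$\spr T(z)\le Q^K\liminf_{M\to\infty}\|Z_{N,M}(z)\|^{1/M},\qquad\text{and}\qquad \spr E(z)\le Q^K\ \text{ for }|z|=1.$$
\end{lem}

\begin{proof}
We obtain $T(z)^M$ from $Z_{N,M}(z)$ by identifying the two vertical sides and summing over the inner vertices of the seam. This sends each $\delta_p$ to some $Q^j\delta_{p'}$ with $0\le j\le M$. By Lemma \ref{l:coef}, the coefficients of $T(z)^M$ have $\ell^1$ norm at most $Q^{K(N+M)}\|Z_{N,M}(z)\|$. Take $M$-th roots.

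In the same way $E(z)^M$ comes from a rectangle of height $2M$. By Proposition \ref{p:fusion} this rectangle is a product of $NM$ operators $U(z)$, so its norm is at most $1$.
\end{proof}

\section{The Elliptic Central Character}

In \cite{EM}, an elliptic central character assigns an elliptic function to each irreducible representation, compatibly with shifts and multiplicatively on subquotients of tensor products. Our R-matrix belongs to the three dimensional representation $V$ of the quantum affine algebra of type $A_2^{(2)}$, and Proposition \ref{p:R}(b) reflects the occurrence of $V$ in $V(x^{-1})\otimes V(x)$. This explains the name in the following definition. The proofs use only the definition, and no representation theory of that algebra.

\begin{defn}
An {\bf elliptic central character} is a nonzero meromorphic function $\chi$ on $\C^*$ such that
\begin{equation}\label{e:ecc}
\chi(z/x)\,\chi(xz)=\chi(z).
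\end{equation}
\end{defn}

Applying \eqref{e:ecc} twice gives $\chi(z)\chi(x^3z)=1$, so $\chi$ is a function on the elliptic curve $\C^*/x^{6\Z}$. The only constant character is $1$. Hence a character is determined by its divisor.

The function $\tau$ is an example. From $\Theta(x^6z)=-z^{-1}\Theta(z)$ we see that it is elliptic, with simple zeros at $x,x^2$ and simple poles at $x^4,x^5$. So $\tau(z/x)\tau(xz)/\tau(z)$ is constant. Since $\tau(z)\tau(1/z)=1$, the numerator equals $\tau(xz)/\tau(x/z)$, which tends to $-1=\tau(1)$ as $z\to1$. The constant is therefore $1$.

Consider the annuli
$$A=\{|x|^3\le|z|\le1\},\qquad B=\{|x|^2\le|z|\le|x|\},$$
and put $z_0=|x|^{3/2}$. The function $\tau$ is holomorphic on $A$ and has modulus $1$ on its boundary, so $|\tau|<1$ in the interior. Since $\tau(x^3/z)=\tau(z)$, we have $|\tau|\le\theta$ on $B$. Let $\theta_1<1$ be the maximum of $|\tau|$ on $|x|^{5/2}\le|z|\le|x|^{1/2}$.

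\begin{lem}\label{l:class}
Let $\chi$ be an elliptic central character.
\begin{enumerate}
\item If $\chi$ has no poles in the interior of $A$, it is a finite product of functions $\tau(az)$ with $|x|\le|a|\le|x|^{-1}$. Hence $\chi=1$ or $|\chi(z_0)|\le\theta_1$.
\item If $\chi$ has no poles for $|x|^4<|z|<|x|^{-1}$, it is a finite product of functions $\tau(az)$ with $|a|=1$. Hence $\chi(z_0)\neq0$, and either $\chi=1$ or $|\chi|\le\theta$ on $B$.
\end{enumerate}
\end{lem}

\begin{proof}
We match the divisor on each orbit $x^\Z w$, where $|x|<|w|\le1$. The orders $n_j$ of $\chi$ at $x^jw$ satisfy $n_{j-1}+n_{j+1}=n_j$. So they are determined by two consecutive ones, and have the form
$$\begin{matrix}x^{-1}w&w&xw&x^2w&x^3w&x^4w\\ -r&p&p+r&r&-p&-p-r\end{matrix}$$

(a) If $|w|<1$, then $p,r\ge0$, and we take $\tau(xz/w)^p\tau(z/w)^r$. If $|w|=1$, then $n_1,n_2\ge0$, and we take $\tau(xz/w)^{n_1}\tau(z/(xw))^{n_2}$.

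(b) If $|w|<1$, the first five orders in the table are nonnegative, so $p=r=0$. If $|w|=1$, the middle four are nonnegative, so $p=0$ and $r\ge0$. We take $\tau(z/w)^r$.
\end{proof}

By an {\it eigenvalue} we mean a function $t(z)$ such that $T(z)v=t(z)v$ for all $z$, for some nonzero $v$ in a $\mathcal P_N$-module. Call $\zeta$ {\it $k$-admissible} if $|x|^{1/2}\le|\zeta_j|\le|x|^{-1/2}$ for $j\le2k$, and $|\zeta_j|=1$ for $j>2k$. The next proposition says that \eqref{e:ecc} holds for transfer matrices, up to an exponentially small error.

\begin{prop}\label{p:bounds}\hfill
\begin{enumerate}
\item For real $Q\ge Q_0$, every eigenvalue satisfies
$$|t(z/x)t(xz)-t(z)|\le Q^K|\tau(z)|^N,\qquad z\in A.$$
\item For integers $Q\ge5$ and $k\geq 1$ there is a constant $C$, independent of $N$, such that on $\mathcal H_N$
$$\|T(z;\zeta)\|\le C,\qquad\|E(z;\zeta)\|\le C\prod_{j>2k}|\tau(\zeta_jz)|$$
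for all $z\in A$ and all $k$-admissible $\zeta$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By Proposition \ref{p:fusion}(a,b), $E(z)/\tau(z)^N$ is holomorphic on $A$. By Lemma \ref{l:close} and \eqref{e:transp}, its spectral radius is at most $Q^K$ on both boundary circles. Apply the maximum principle to its eigenvalue on $v$.

(b) Similarly, $T(z;\zeta)$ and $E(z;\zeta)/\prod_{j>2k}\tau(\zeta_jz)$ are holomorphic on $A$. By \eqref{e:transp} and the maximum principle, it is enough to bound them for $|z|=1$. Cut the cylinder along one column, and fix the two (respectively three) colors on the cut. What remains is a submatrix of a product of $N$ operators $S(\zeta_jz)$ (respectively $U(\zeta_jz)$). All but $2k$ of them have norm at most $1$, and the others are bounded. Summing over the colors on the cut costs a factor of at most $Q^3$.
\end{proof}

A nonzero holomorphic function on the interior of $A$, which satisfies \eqref{e:ecc} on the interior of $B$, extends by means of \eqref{e:ecc} to an elliptic central character.

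\begin{cor}\label{c:limit}
Let $Q\ge5$ be an integer. Any sequence of eigenvalues $t_N$ on $\mathcal H_N$, with $N\to\infty$, has a subsequence which converges uniformly on $B$. The limit is either $0$ or a character as in Lemma \ref{l:class}(b).
\end{cor}

\begin{proof}
By Montel's theorem we may assume that $t_N\to\chi$ locally uniformly in the interior of $A$. Suppose $\chi\ne0$. By Proposition \ref{p:bounds} it is a character, and in the interior of $A$
$$t_N(z/x)\,t_N(xz)=t_N(z)+o(1).$$
Choose $r<1$ close to $1$, such that $\chi$ has no zeros of modulus $r|x|$. Then the $t_N$ are uniformly bounded on the circle of radius $r/|x|$. Likewise they are uniformly bounded on circles of radius arbitrarily close to $|x|^4$. They are holomorphic between these circles. By the maximum principle and Vitali's theorem, $\chi$ is holomorphic for $|x|^4<|z|<|x|^{-1}$.
\end{proof}

\section{The Principal Block}

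We now single out the eigenvalues which belong to the character $\chi=1$.

\begin{defn}
An eigenvalue $t$ is {\bf principal} if $|t-1|\le1/2$ on $B$.
\end{defn}

\begin{lem}\label{l:isol}
There is $N_0$, depending only on $Q_0$, such that for $N\ge N_0$ and $Q\ge Q_0$ every principal eigenvalue satisfies
$$|t-1|\le Q^K\theta^N\le1/4\quad\text{on }B.$$
\end{lem}

\begin{proof}
The number $\theta<1$ is continuous in $Q$, and it is $O(1/Q)$ as $Q\to\infty$. So $\theta\le Q^{-c}$ for some $c>0$ and all $Q\ge Q_0$. Thus $Q^K\theta^N\to0$ uniformly in $Q$, for any $K$.

By Proposition \ref{p:bounds}(a), for large $N$ we have on $B$
$$t(z/x)\,t(xz)=t(z)\,e^{b(z)},$$
where $b=\sum b_jz^j$ is holomorphic and $|b|\le4Q^K\theta^N$. Hence $t$ has no zeros on $x^{-1}B\cup B\cup xB=A$. Its winding number is $0$, since $|t-1|\le 1/2$ on $B$. So $\log t=\sum l_jz^j$ is holomorphic on $A$. Comparing coefficients,
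$$l_0\in b_0+2\pi i\Z,\qquad l_j=\frac{b_j}{x^j+x^{-j}-1}\quad(j\ne0).$$
On $B$ we have $|b_jz^j|\le\max_B|b|$. The sum $\sum_j|x^j+x^{-j}-1|^{-1}$ is bounded for $Q\ge Q_0$. The lemma follows after enlarging $K$.
\end{proof}

The commutative subalgebra of $\mathcal P_N$ generated by $1$ and the $T(z)$ is a direct sum of blocks, one for each eigenvalue. Let $\Pi$ be the sum of the idempotents of the blocks with principal eigenvalue.

\begin{thm}\label{t:block}
For $N\ge N_0$ and all real $Q\ge Q_0$ we have $\tr\Pi=1$.
\end{thm}

\begin{proof}
Fix $N\ge N_0$.

\noindent{\bf Step 1}. The element $\Pi$ is continuous in $Q$.

Indeed, $\kappa(z)^NT(z)$ is a Laurent polynomial whose coefficients commute and are continuous in $Q$. At a given $Q_1$, choose a linear combination $X$ of these coefficients which separates the distinct eigenvalues. For $Q$ near $Q_1$, every eigenvalue is close to an eigenvalue at $Q_1$. By Lemma \ref{l:isol}, one of the two is principal if and only if the other is. So near $Q_1$ the element $\Pi$ is the integral of the resolvent of $X$ over a fixed contour.

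\noindent{\bf Step 2}. Let $Q\to\infty$ through the integers.

Uniformly on $B$ we have $\alpha/\kappa=Q^{-1}(1+o(1))$, while $\beta/\alpha$ and $\gamma/\alpha$ stay bounded. So all entries of $T(z)$ on $\mathcal H_N$ are $O(Q^{-N})$, and they equal $Q^{-N}(1+o(1))$ when the $2N$ colors are distinct. Hence the Hilbert--Schmidt distance from $T(z)$ to the projection on constant functions tends to $0$, uniformly on $B$. For large $Q$, therefore, exactly one vector $\psi$ of the orthonormal eigenbasis has a principal eigenvalue, and $\Pi$ acts as $\psi\psi^*$. The line of $\psi$ is stable under permutations of the colors, and it is not orthogonal to the constants. So $\psi$ is invariant, that is, it is a combination of the $\delta_p$.

Let $\mathcal J\subset\mathcal P_N$ be the ideal spanned by the kernels $\delta_p(\sigma)\delta_{p'}(\sigma')$. The action on $\mathcal H_N$ is faithful for $Q\geq 2N$. We have thus shown that $\Pi\in\mathcal J$ and $\tr\Pi=1$ for large integers $Q$.

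\noindent{\bf Step 3}. The rank of a continuous family of idempotent matrices is constant.

Applying this to the action of $\Pi$ on $\mathcal P_N/\mathcal J$, we get $\Pi\in\mathcal J$ for all $Q\ge Q_0$. For an element of $\mathcal J$, the number $\tr$ equals the ordinary trace of its action on the space of kernels on one row. Indeed, for $\delta_p(\sigma)\delta_{p'}(\sigma')$ both are $\sum_\sigma\delta_p(\sigma)\delta_{p'}(\sigma)$. So $\tr\Pi$ is a rank, and it does not depend on $Q$.
\end{proof}

\begin{cor}\label{c:gap}
Let $Q\ge5$ be an integer, and let $N\to\infty$.
\begin{enumerate}
\item There is exactly one principal eigenvalue $t_0$ on $\mathcal H_N$. It is simple, and $t_0=1+O(\theta^N)$ on $B$.
\item All other eigenvalues on $\mathcal H_N$ satisfy $|t|\le\theta+o(1)$ on $B$.
\item For every $\eta>0$ there is $\eta'>0$ such that, for large $N$, $|t(x)|\ge\eta$ implies $|t(z_0)|\ge\eta'$.
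\end{enumerate}
\end{cor}

\begin{proof}
Part (a) follows from Theorem \ref{t:block} and Lemma \ref{l:isol}. A sequence of eigenvalues which are not principal cannot converge to $1$ uniformly on $B$. So a sequence violating (b) or (c) would contradict Corollary \ref{c:limit} and Lemma \ref{l:class}(b).
\end{proof}

\section{Proof of Theorem \ref{t1}}

Let $Y=W^{mn}Z_{m,n}(x)$. By \eqref{e:special}, $Y$ counts the proper colorings of the triangulated rectangle with given boundary colors. Its coefficients are polynomials in $Q$, so it is also defined at $Q=4$. We claim that for all real $Q\ge4$
\begin{equation}\label{e:Y}
\|Y\|\ge W^{mn},\qquad \tr Y^*Y\le Q^{m+n+1}\,W^{2mn}.
\end{equation}

First let $Q>4$. By Theorem \ref{t:block} there is a principal eigenvalue for large $N$, so $\spr T(x)\ge1/2$. If $m|N$ and $n|M$, then $Z_{N,M}(x)$ is a product of $NM/(mn)$ copies of $Z_{m,n}(x)$. Lemma \ref{l:close} gives
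$$1/2\le Q^K\|Z_{m,n}(x)\|^{N/(mn)}.$$
Letting $N\to\infty$, we get the first inequality.

The function $\tr Z_{m,n}(z)^*Z_{m,n}(z)$ is subharmonic on $A$ by (T3). For $|z|=1$ it is at most $Q^{m+n+1}$, since $\|Z_{m,n}(z)\|\le1$. It is the sum of $|Z_{m,n}(z)|^2$ over all boundary colors. Reflecting the rectangle, we see that it is invariant under $z\mapsto x^3/z$. So the bound holds on both boundary circles, and hence at $z=x$. This is the second inequality.

Now let $Q\to4$. Put $u=x^6$ and $(a)_\infty=\prod_{j\ge0}(1-au^j)$. Then
$$W(Q)=u^{-1/6}\,\frac{(u^{2/3})_\infty^2}{(u^{1/3})_\infty(u)_\infty}\cdot\frac{(-u^{1/2})_\infty(-u^{5/6})_\infty}{(-u^{1/6})_\infty(-u^{7/6})_\infty}.$$
As $u\to1$ we have $(1-u)^{1-a}(u)_\infty/(u^a)_\infty\to\Gamma(a)$ and $(-u^a)_\infty/(-u^b)_\infty\to2^{b-a}$ \cite[Chapter 1]{GR}. Hence $W(Q)\to W(4)$. By continuity, \eqref{e:Y} holds for $Q=4$.

Finally, let $Q\geq 4$ be an integer. Then $Y$ is a nonnegative matrix with at most $Q^{2(m+n)}$ nonzero entries, whose sum is $P_{m,n}(Q)$. By (T3) and the Cauchy--Schwarz inequality,
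$$\|Y\|\le P_{m,n}(Q)\le Q^{m+n}\,(\tr Y^*Y)^{1/2}.$$
Together with \eqref{e:Y}, this gives Theorem \ref{t1}.

\section{Proof of Theorem \ref{t2}}

Fix an integer $Q\ge5$, and write $T=T(x)$, acting on $\mathcal H_N$. The nonzero entries of $T$ equal $W^{-N}$. By Theorem \ref{t1}, a translation invariant measure on proper colorings has entropy at most $\log W$.

\subsection{Decay of correlations}

Let $N$ be large. By Corollary \ref{c:gap} and the Perron--Frobenius theorem, $\lambda=t_0(x)$ is positive and has a nonnegative unit eigenvector $\psi$. Since $T$ is normal, $T^\top\psi=\lambda\psi$. Give to consecutive rows $\sigma^0,\dots,\sigma^n$ the probability
$$\lambda^{-n}\,\psi(\sigma^0)\,T(\sigma^0,\sigma^1)\cdots T(\sigma^{n-1},\sigma^n)\,\psi(\sigma^n).$$
This defines a stationary Markov chain, that is, a measure $\mu_N$ on colorings of the cylinder. It is also invariant under rotations of the cylinder, since $\psi$ is unique. Its entropy per vertex is $\log W+N^{-1}\log\lambda$. By subadditivity of entropy, any local limit point $\mu$ of the $\mu_N$ has entropy at least $\log W$. So $\mu$ is a measure of maximal entropy.

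If $f,g$ are functions of mean zero of the rows $0$ and $n$, then
$$|\mu_N(\bar fg)|=|\langle f\psi,(T/\lambda)^ng\psi\rangle|\le(\theta+o(1))^n\|f\|_2\|g\|_2$$
by Corollary \ref{c:gap}. By the Markov property, the same bound holds for functions of the rows $\le0$ and $\ge n$. Pass to the limit for local functions, and use their density in $L^2(\mu)$. This gives Theorem \ref{t2}(b) for horizontal lines. Part (a) will imply that $\mu$ is invariant under rotations of the lattice, which gives the other two directions.

\subsection{Inhomogeneous transfer matrices}

To prove uniqueness we will exchange the roles of rows and columns. The resulting matrices need not be normal, so we bound their resolvents. Let $r=(1-\theta_1)/3$ and
$$\Lambda=\{\lambda\in\C:\ |\lambda|\ge1-2r,\ |\lambda-1|\ge r\}.$$

\begin{prop}\label{p:res}
Fix $k\ge1$. For large $N$ and $k$-admissible $\zeta$, the resolvent of $T(z_0;\zeta)^k$ exists on $\Lambda$, and is bounded there uniformly in $N$ and $\zeta$. This matrix has exactly one eigenvalue with $|\lambda-1|<r$, counted with multiplicity. That eigenvalue tends to $1$ as $N\to\infty$, uniformly in $\zeta$.
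\end{prop}

\begin{proof}
Take any sequences $N_i\to\infty$ and $\zeta^{(i)}$. Let $\mathfrak B$ be the Banach algebra of bounded sequences of operators on $\mathcal H_{N_i}$, modulo the sequences which tend to zero. By Proposition \ref{p:bounds}(b) and Cauchy's estimates, the $T(z;\zeta^{(i)})$ define a holomorphic function $\mathbf T$ from the interior of $A$ to $\mathfrak B$. Its values commute, and they satisfy \eqref{e:ecc} exactly on the interior of $B$.

Every point of the spectrum of $\mathbf T(z_0)$ has the form $\varphi(\mathbf T(z_0))$, where $\varphi$ is a multiplicative functional on the closed unital subalgebra generated by the $\mathbf T(z)$. The function $\varphi\circ\mathbf T$ is zero or an elliptic central character. By Lemma \ref{l:class}(a), the spectrum of $\mathbf T(z_0)^k$ lies in $\{1\}\cup\{|\lambda|\le\theta_1\}$. So if $\lambda_i$ converges to a point outside this set, the inverses of $\lambda_i-T(z_0;\zeta^{(i)})^k$ exist and are bounded for large $i$.

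The sequences were arbitrary, and large $\lambda$ cause no trouble by Proposition \ref{p:bounds}(b). This proves all the statements except the count of eigenvalues. The set of $k$-admissible $\zeta$ is connected, and no eigenvalue crosses the circle $|\lambda-1|=r$. So we may count at $\zeta=(1,\dots,1)$, where Corollary \ref{c:gap} applies.
\end{proof}

\subsection{Uniqueness}

Let $f$ be a real function of the colors on $\{0,\dots,k\}^2$, with $|f|\le1$. Let $N=kn$, and divide a strip of $k$ rows of squares on the cylinder into $n$ blocks of size $k\times k$. Let $f_1,\dots,f_n$ be the translates of $f$ to these blocks. Define a matrix $F_s$ on $\mathcal H_N$ by inserting the weight $\exp(s\sum_i f_i)$ into the sum which defines $T^k$.

We have $T^\top=T(x^2)$ and $T(z_0)^*=T(-z_0)$. So for real $s$, the squared Hilbert--Schmidt norm of $F_sT(z_0)^M$ is a sum over colorings of a torus. This torus has $k$ rows with parameter $x^2$, then $k$ with parameter $x$, then $M$ with parameter $z_0$, and $M$ with parameter $-z_0$. Summing instead by groups of $k$ columns, we get
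\begin{equation}\label{e:swap}
\|F_sT(z_0)^M\|_{HS}^2=\tr C_{M,s}^{\,n},
\end{equation}
where $C_{M,s}$ acts on $\mathcal H_{2k+2M}$, is entire in $s$, and does not depend on $n$. Since $S_z$ is invariant under diagonal reflection, $C_{M,0}=T(z_0;\zeta)^k$ for a $k$-admissible $\zeta$.

\begin{lem}\label{l:upper}
There are $s_0,c>0$, independent of $M$, such that for large $M$ and real $|s|\le s_0$,
$$\log\spr C_{M,s}+\log\spr C_{M,-s}\le cs^2+o(1)\qquad(M\to\infty).$$
\end{lem}

\begin{proof}
The weight inserted in $C_{M,s}$ depends on a bounded number of colors. Expand it in products of indicator functions of single colors. This writes $C_{M,s}$ as a combination of boundedly many products of $k$ matrices $T(z_0;\zeta)$ and diagonal projections. By Proposition \ref{p:bounds}(b), $\|C_{M,s}-C_{M,0}\|=O(|s|)$ for complex $|s|\le1$, uniformly in $M$.

By Proposition \ref{p:res}, for $s$ in a fixed disc the matrix $C_{M,s}$ has no spectrum in $\Lambda$, and it has one simple eigenvalue $\lambda_M(s)$ with $|\lambda_M(s)-1|<r$. Thus $\spr C_{M,s}=|\lambda_M(s)|$. The functions $\log\lambda_M(s)$ are holomorphic and uniformly bounded, and $\lambda_M(0)\to1$. Apply Cauchy's estimate to their even parts.
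\end{proof}

\begin{lem}\label{l:lower}
Let $\nu$ be any measure of maximal entropy. For all $M$ and real $|s|\le1$,
$$\log\spr C_{M,s}\ge2s\,\nu(f).$$
\end{lem}

\begin{proof}
We first show that for large $N$ and all $m\ge0$
\begin{equation}\label{e:glue}
\|F_sT^m\|\ge\exp\big(sn\,\nu(f)-c_1(m+1)\big),
\end{equation}
where $c_1$ depends only on $Q$ and $k$.

Take a cylinder of height $H=l(k+m)$, and color its columns $0,\dots,N-3$ according to $\nu$. The entropy of this coloring is at least $(N-2)H\log W$. The remaining two columns can always be colored. Indeed, go through them row by row, from left to right. Each vertex then has at most two earlier neighbors in these columns, and at most two neighbors outside them, while $Q\ge5$. We fix one rule for this extension.

Recall that $\log\sum_\omega e^{h(\omega)}$ is at least the entropy of any distribution of $\omega$ plus the mean of $h$. In each strip, at most three of the $f_i$ depend on vertices outside the part colored by $\nu$, or cross the seam. With $\mathbf 1$ the all-ones vector, we get
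$$NH\log W+\log\langle\mathbf 1,(F_sT^m)^l\mathbf 1\rangle\ge(N-2)H\log W+l\,(sn\,\nu(f)-6).$$
Dividing by $l$ and letting $l\to\infty$ gives \eqref{e:glue}.

Let $\Pi_\eta$ be the projection on the span of the eigenvectors with $|t(x)|\ge\eta$. By Corollary \ref{c:gap}, $\|T^m\|\le2$ for $m\le N$ and $N$ large. Entrywise comparison with $T^k$ gives $\|F_s\|\le2e^n$. Hence
$$\|F_sT^m\|\le2\|F_s\Pi_\eta\|+2e^n\eta^m.$$
Fix $0<\varepsilon<1$ and take $m=\lfloor\varepsilon n\rfloor$. Choose $\eta$ with $\varepsilon\log(1/\eta)>2+c_1\varepsilon$. Then the last term is negligible compared with the right side of \eqref{e:glue}, so
$$\liminf_{n\to\infty}\ n^{-1}\log\|F_s\Pi_\eta\|\ge s\,\nu(f)-c_1\varepsilon .$$
On the other hand, compute the left side of \eqref{e:swap} in the orthonormal eigenbasis. By Corollary \ref{c:gap}(c),
$$\eta'^{\,2M}\,\|F_s\Pi_\eta\|^2\le\tr C_{M,s}^{\,n}\le Q^{2k+2M}(\spr C_{M,s})^n .$$
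Let $n\to\infty$, and then $\varepsilon\to0$.
\end{proof}

Now let $\nu,\nu'$ be two measures of maximal entropy. Apply Lemma \ref{l:lower} to $(\nu,s)$ and to $(\nu',-s)$, add the results, and let $M\to\infty$. By Lemma \ref{l:upper},
$$2s\,(\nu(f)-\nu'(f))\le cs^2\qquad\text{for }|s|\le s_0.$$
Hence $\nu(f)=\nu'(f)$. As $k$ and $f$ were arbitrary, $\nu=\nu'$. Parts (a) and (b) of Theorem \ref{t2} are proved.

\subsection{The torus}

The torus has $W^{N^2}\tr T^N$ colorings. Exchange rows and columns as in \eqref{e:swap}, but without the factor $F_s$. Proposition \ref{p:res}, with $k=1$ and all $\zeta_j=\pm1$, gives
$$\eta'^{\,2M}\,{\rm rank}\,\Pi_\eta\le\|T(z_0)^M\|^2_{HS}\le Q^{2M}(1+\varepsilon_M)^N,$$
where $\varepsilon_M\to0$ as $M\to\infty$. So ${\rm rank}\,\Pi_\eta=e^{o(N)}$ for every $\eta\in(0,1)$. Take $\eta=\theta/Q$. By Corollary \ref{c:gap},
$$|\tr T^N-1|\le O(N\theta^N)+e^{o(N)}(\theta+o(1))^N+Q^N\eta^N=O(\theta'^N).$$
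By subadditivity, every local limit point of the uniform measures on the tori has entropy $\log W$, and so it equals $\mu$. This proves Theorem \ref{t2}(c).

\appendix
\section*{Appendix}

\section{Proof of Proposition \ref{p:R}(b)}

By \eqref{e:g}, $\kappa(z)\kappa(x^2z)=(1-x^2z)(1-x^3/z)\kappa(xz)$. After replacing $z$ by $xz$, we must therefore show that
\begin{equation}\label{e:boot}
\sum_oR_z(a,b,p,o)\,R_{x^2z}(o,p,b',a')=(1-x^2z)(1-x^3/z)\,R_{xz}(a,b,b',a').
\end{equation}
Both sides vanish if $a=b$ or $a'=b'$. So we may assume that the pentagon $a,b,p,b',a'$ is properly colored.

Write $\alpha,\beta,\gamma$ for the values at $z$, and $\alpha',\beta',\gamma'$ for the values at $x/z$. By crossing symmetry, the left side of \eqref{e:boot} is
$$\sum_{o\ne a,a',p}(\alpha+\beta\delta_{ap}+\gamma\delta_{ob})(\alpha'+\beta'\delta_{a'p}+\gamma'\delta_{ob'}).$$
The sum has $Q-3+\delta_{ap}+\delta_{a'p}$ terms, and $\delta_{ap}\delta_{a'p}=\delta_{ap}\delta_{ab'}=\delta_{a'p}\delta_{a'b}=0$. Hence it equals
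\begin{align*}
&(Q-3)\alpha\alpha'+\gamma\alpha'+\gamma'\alpha+\gamma\gamma'\delta_{bb'}-\gamma\alpha'\delta_{a'b}-\gamma'\alpha\,\delta_{ab'}\\
&\quad+\big(\alpha\alpha'+(Q-2)\alpha'\beta+\gamma'\beta\big)\delta_{ap}+\big(\alpha\alpha'+(Q-2)\alpha\beta'+\gamma\beta'\big)\delta_{a'p}.
\end{align*}
From
$$\frac\gamma\alpha=\frac{z-x^2}{x(z-1)},\qquad\frac\beta\alpha=\frac{x(z-x)}{z-x^3},\qquad\frac{\gamma'}{\alpha'}=\frac{1-xz}{x-z}$$
we find
$$\frac\alpha\beta+\frac{\gamma'}{\alpha'}=x+x^{-1}=2-Q,\qquad\Big(1+\frac\gamma\alpha\Big)\Big(1+\frac{\gamma'}{\alpha'}\Big)=\frac{(1+x)^2}x=4-Q.$$
The first identity, and its image under $z\mapsto x/z$, show that the coefficients of $\delta_{ap}$ and $\delta_{a'p}$ vanish. The second shows that the constant term is $-\gamma\gamma'$. So the sum is
$$-\gamma\gamma'\,[b\ne b']\Big(1+\frac\alpha\gamma\,\delta_{ab'}+\frac{\alpha'}{\gamma'}\,\delta_{a'b}\Big).$$
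This is the right side of \eqref{e:boot}, because
$$\frac\alpha\gamma=\frac{\beta(xz)}{\alpha(xz)},\qquad\frac{\alpha'}{\gamma'}=\frac{\gamma(xz)}{\alpha(xz)},\qquad-\gamma\gamma'=(1-x^2z)(1-x^3/z)\,\alpha(xz).$$

\section{Proof of Proposition \ref{p:R}(c)}

Put $z_1=z$, $z_2=w$, $z_3=x^3/(zw)$. Both sides of the identity are kernels on a properly colored hexagon $a_1,b_3,a_2,b_1,a_3,b_2$. By crossing symmetry, the identity says that
$$\Sigma=\sum_o\ \prod_{i\in\Z/3}R_{z_i}(a_{i+1},o,a_{i+2},b_i)$$
is invariant under exchanging all $a_i$ with $b_i$. This statement is cyclically symmetric in $z_1,z_2,z_3$.

It holds for $z_1=1,x^2,x^3$. Indeed, by \eqref{e:special}, \eqref{e:boot} and Proposition \ref{p:R}(a), in these cases $\Sigma$ is a scalar multiple of
$$R_{z_2}(a_3,b_1,a_1,b_2)\,R_{z_2}(b_3,a_1,b_1,a_2),\qquad R_{xz_2}(a_3,b_2,b_3,a_2),\qquad\delta_{a_2a_3}\delta_{b_2b_3},$$
respectively, and each of these is invariant. By symmetry it also holds for $z_3=1,x^2,x^3$. For generic fixed $z_2$ this gives six distinct values of $z_1$. But $\Sigma$ is a Laurent polynomial in $z_1$ with exponents between $-2$ and $2$. So the identity holds for all $z_1$.

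\end{document}
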